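\documentclass[11pt]{amsart}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\mass}{m_{\mathrm{GBC}}}
\numberwithin{equation}{section}
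\title[The critical exponent for Gauss--Bonnet curvature]{The critical H\"older exponent\\ for the Gauss--Bonnet curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Gromov proved that a lower bound on scalar curvature survives uniform
limits of metrics. We determine the corresponding threshold for the
Gauss--Bonnet curvature $L_2$ in every dimension $n\ge5$: lower bounds
survive $C^{1,\alpha}$ limits exactly when $\alpha>1/3$. At the endpoint,
an arbitrarily $C^{1,1/3}$-small perturbation brings $L_2$ uniformly close
to any prescribed function, while the scalar curvature stays uniformly
close to its initial value. The construction adapts the cubic variation
that Z.~Wang used for total mean curvature. It follows that every closed
manifold of positive scalar curvature in these dimensions has a metric
with $R>0$ and $L_2>0$. We also show that these two inequalities together
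do not force the Gauss--Bonnet--Chern mass to be nonnegative.
\end{abstract}
\maketitle

\section{Introduction}

A lower bound on scalar curvature involves two derivatives of the metric,
yet it is stable under very weak convergence. Gromov \cite{Gro} proved
that if smooth metrics $g_i$ with $R(g_i)\ge\kappa$ converge uniformly to
a smooth metric $g$, then $R(g)\ge\kappa$; see also \cite{Bam}. Upper
bounds have no such stability, by the $h$-principle of Lohkamp \cite{Loh}.
The positive mass theorem and the topological obstructions to $R>0$ are
global forms of the same one-sided rigidity.

Scalar curvature is the first of the Gauss--Bonnet, or Lovelock,
curvatures. The second is
\[
 L_2=|\Rm|^2-4|\Ric|^2+R^2 .
\]
In dimension four this is the Chern--Gauss--Bonnet integrand. In higher
dimensions it appears in Weyl's tube formula and in the action of
Gauss--Bonnet gravity. Several parts of the theory of scalar curvature
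have analogues for $L_2$. Labbi \cite{Lab1} showed that $L_2>0$ is
preserved by surgeries of codimension at least five, and Botvinnik--Labbi
\cite{BL} used surgery to construct such metrics on highly connected
manifolds. Ge--Wang--Wu \cite{GWW1} defined the Gauss--Bonnet--Chern mass
\begin{equation}\label{eq:mass-def}
 \mass(g)=c_n\lim_{r\to\infty}\int_{S_r}P^{ijkl}\partial_lg_{jk}\nu_i\,dS,
 \qquad c_n=\frac1{2(n-1)(n-2)(n-3)|S^{n-1}|},
\end{equation}
where $P$ is the divergence-free tensor, linear in curvature, with
$L_2=P^{ijkl}R_{ijkl}$. It is a geometric invariant if $n\ge5$, $L_2$ is
integrable, and $g$ is asymptotically flat of order $\sigma>(n-4)/3$,
meaning that $|g-\delta|+r|\partial g|+r^2|\partial^2g|=O(r^{-\sigma})$.
They proposed the following.

\begin{conjecture}\label{conj}
Under these assumptions, $L_2\ge0$ implies $\mass\ge0$.
\end{conjecture}

They proved it for graphs in $\R^{n+1}$ \cite{GWW1}, and for conformally
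flat metrics on $\R^n$ under the additional hypothesis $R\ge0$
\cite{GWW2}. This raises two questions. In which topology are lower
bounds on $L_2$ stable? Does the sign of $L_2$ carry further information
once the scalar curvature is controlled? Our first two theorems answer
them.

\begin{theorem}\label{thm:flex}
Let $(M,g)$ be a smooth Riemannian manifold of dimension $n\ge5$, let
$d\in C_c^\infty(M)$, and let $\Omega$ be an open neighborhood of
$\supp d$. For every $\epsilon>0$ there is a smooth metric
$\widetilde g$, equal to $g$ outside a compact subset of $\Omega$, with
\[
 \|\widetilde g-g\|_{C^{1,1/3}}<\epsilon,\qquad
 |R(\widetilde g)-R(g)|<\epsilon,\qquad
 |L_2(\widetilde g)-L_2(g)-d|<\epsilon .
\]
\end{theorem}

\begin{theorem}\label{thm:limit}
Let $\alpha>1/3$. If smooth metrics $g_i$ converge to a smooth metric $g$
in $C^{1,\alpha}_{\mathrm{loc}}$, then
$L_2(g_i)\,dV_{g_i}\to L_2(g)\,dV_g$ in the sense of distributions. In
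particular, upper and lower bounds on $L_2$ pass to the limit.
\end{theorem}

Thus $1/3$ is the critical exponent, and the endpoint lies on the flexible
side. On a closed manifold of dimension $n\ge5$, every metric is a
$C^{1,1/3}$ limit of metrics with $L_2\to+\infty$ and with uniformly
convergent scalar curvature. In particular, such a manifold has a metric
with $R>0$ and $L_2>0$ if and only if it has one with $R>0$.

Control of scalar curvature also allows us to test
Conjecture~\ref{conj} under both curvature hypotheses of \cite{GWW2}.

\begin{theorem}\label{thm:mass}
Let $n\ge5$, $m<0$, and $(n-4)/3<\sigma<(n-4)/2$. There is a smooth
complete metric $g$ on $\R^n$, asymptotically flat of order $\sigma$, with
\[
 R(g)>0,\qquad L_2(g)>0,\qquad L_2(g)\in L^1,\qquad \mass(g)=m .
\]
\end{theorem}

Perturbations in one variable do not produce the effect in
Theorem~\ref{thm:flex}. Indeed, let $g=dt^2+G(t)$ be a metric on a torus
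whose slices are flat, with shape operator $A$. Then
\[
 \int L_2\,dV=-8\int\sigma_4(A)\,dV,
\]
which is small whenever $g$ is $C^1$-close to a constant metric.

We use instead the idea behind Z.~Wang's fill-ins with unbounded total
mean curvature \cite{Wang}. There the first two variations of a curvature
integral vanish at a flat metric, three resonant Fourier modes make the
third variation nonzero, and the gain is amplified by rescaling and then
localized. The same resonance underlies \v Sver\'ak's example in the
calculus of variations \cite{Sve}. We apply it to $\int L_2$ in the
interior. The new difficulty is that we need pointwise control. The gain
has order one, but the individual terms of $L_2$ are unbounded, and there
is no elliptic conformal correction to remove them. We cancel them by two
explicit families of correctors.

The dyadic summation in the proof of Theorem~\ref{thm:limit} is of the
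kind used for the Onsager exponent \cite{CET} and for Hessian determinants
\cite{BJ}. The end in Theorem~\ref{thm:mass} uses the averaged quadratic
effect of a rapid oscillation, as in Isaacson's treatment of gravitational
waves \cite{Isa}.

Our results have two limitations. Theorem~\ref{thm:flex} prescribes the
two curvatures up to an arbitrarily small error, not exactly. Also, we do
not treat the higher Gauss--Bonnet curvatures.

Throughout, a bar denotes the average over the periodic variables
$\theta$, and $\sigma_p$ is the $p$-th elementary symmetric function. For
covectors we write
\[
 [\zeta]=\zeta\otimes\zeta,\qquad
 \zeta\odot\eta=\zeta\otimes\eta+\eta\otimes\zeta .
\]

\section{The cubic mechanism}

In this section we compute the third variation on which the construction
rests. Its localization is carried out in the next section.

We regard $2$-tensors and curvature tensors as double forms, with product
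and trace
\[
 (\alpha\otimes\beta)(\alpha'\otimes\beta')
 =(\alpha\wedge\alpha')\otimes(\beta\wedge\beta'),\qquad
 \Tr(\alpha\otimes\beta)=\langle\alpha,\beta\rangle_g .
\]
The product is commutative on forms of bidegree $(p,p)$. Juxtaposition of
tensors always means this product, and $\circ$ denotes composition of
endomorphisms. For symmetric $2$-tensors,
$\Tr(AB)=\tr A\tr B-\langle A,B\rangle$ and $\Tr(A^p)=p!\,\sigma_p(A)$.
Moreover,
\[
 R=2\Tr\Rm,\qquad L_2=4\Tr(\Rm^2).
\]
If $\varpi$ is a decomposable form spanning a subspace $\Pi$ of covectors,
then
\begin{equation}\label{eq:restrict}
 \Tr\bigl((\varpi\otimes\varpi)\Theta\bigr)=|\varpi|^2\Tr(\Theta_\perp),
\end{equation}
where $\Theta_\perp$ is the projection of $\Theta$ to $\Pi^\perp$. In
coordinates,
\begin{equation}\label{eq:Rm}
 \Rm(g)=-\frac12\sum_{p,q}(dx^p\otimes dx^q)\,\partial_p\partial_qg
 +\text{terms quadratic in }\partial g .
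\end{equation}
We use the first variation formula for $L_2$; see \cite{Lab2}. For a path
of metrics $g_s$ with velocity $h$ and a compactly supported function
$\psi$, it gives
\begin{equation}\label{eq:variation}
 \frac d{ds}\int\psi L_2\,dV
 =\int\Bigl(2\psi\Tr(\Rm^2h)-4\Tr(\nabla^2\psi\,\Rm\,h)\Bigr)\,dV,
\end{equation}
with all quantities computed in $g_s$. At a flat metric the first two
variations of $\int L_2\,dV$ therefore vanish.

Let $g$ be a metric on a coordinate domain of dimension $n\ge5$. Let
$e^1,\dots,e^n$ be the orthonormal coframe obtained from
$dx^1,\dots,dx^n$ by the Gram--Schmidt process. Put
\[
 M_1=e^3\odot e^4,\qquad M_1'=[e^3]-[e^4],\qquad
 M_2=e^4\odot e^5,\qquad M_3=e^3\odot e^5 .
\]
These tensors are trace-free and mutually orthogonal, have squared norm
$2$, and annihilate $dx^1$ and $dx^2$. For $\theta\in\T^2$ and amplitudes
$a_i(x)$, set $M(\theta_1)=M_1\cos\theta_1+M_1'\sin\theta_1$ and
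\begin{equation}\label{eq:waves}
 U_1=a_1M(\theta_1),\qquad U_2=a_2M_2\cos\theta_2,\qquad
 U_3=a_3M_3\cos(\theta_1+\theta_2).
\end{equation}
By \eqref{eq:Rm}, the leading curvature of an oscillating tensor
$H(x,\theta)$ is given by the operator
\[
 \K H=-\frac12\sum_{p,q=1}^2(dx^p\otimes dx^q)\,
 \partial_{\theta_p}\partial_{\theta_q}H .
\]
Write $\varpi=dx^1\wedge dx^2$ and $J=|\varpi|^2$.

\begin{lemma}\label{lem:cubic}
The tensor $H_0=U_1+U_2+U_3$ satisfies
\[
 \Tr\K H_0=0,\qquad \Tr\bigl((\K H_0)^2\bigr)=0,\qquad
 \frac23\,\overline{\Tr\bigl((\K H_0)^2H_0\bigr)}=\frac12Ja_1a_2a_3 .
\]
\end{lemma}

\begin{proof}
With $\zeta_1=dx^1$, $\zeta_2=dx^2$ and $\zeta_3=dx^1+dx^2$, we have
$\K U_i=\frac12[\zeta_i]U_i$. This has zero trace, since $U_i$ is
trace-free and annihilates $\zeta_i$. As $[\zeta_i]^2=0$ and
$[\zeta_i][\zeta_j]=\varpi\otimes\varpi$ for $i\ne j$,
\[
 (\K H_0)^2=\tfrac12(\varpi\otimes\varpi)(U_1U_2+U_2U_3+U_3U_1).
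\]
The second identity follows from \eqref{eq:restrict} and orthogonality.

For $i\ne j$, the product $U_i^2U_j$ has zero average, because any two of
the three phases are independent. Hence the average in the third identity
equals $\frac32J\,\overline{\Tr(U_1U_2U_3)}$. The determinant of
$aM_1+bM_2+cM_3$ on $\Span(e^3,e^4,e^5)$ is $2abc$, so
$\Tr(M_1M_2M_3)=2$. The average of
$\cos\theta_1\cos\theta_2\cos(\theta_1+\theta_2)$ is $1/4$, and it is zero
when $\cos\theta_1$ is replaced by $\sin\theta_1$. Thus
$\overline{\Tr(U_1U_2U_3)}=\frac12a_1a_2a_3$.
\end{proof}

On the standard flat torus $(\T^n,g_0)$, take $a_i=1$ and
$g_s=g_0+sH_0(Nx^1,Nx^2)$. Then \eqref{eq:variation} and
Lemma~\ref{lem:cubic} give
\[
 \int_{\T^n}L_2(g_s)\,dV=N^4\Bigl(\tfrac12s^3\Vol(\T^n)+O(s^4)\Bigr).
\]
The gain has order one when $s=N^{-4/3}$, which is the scaling of
$C^{1,1/3}$. Since the gain is cubic in the amplitude, we can also divide
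it among many widely separated frequencies, each with a small amplitude.
This is how we reach the endpoint in Theorem~\ref{thm:flex}.

\section{Local deformation in a coordinate chart}

Let $U\subset\R^n$ be a bounded coordinate domain and let $g$ be a metric
on $U$ with $\kappa^{-1}\delta\le g\le\kappa\delta$. In this section $C$
denotes constants depending only on $n$ and $\kappa$. Constants implicit
in $O(\cdot)$ may depend on all data except the frequency $N$.

The proof of Theorem~\ref{thm:flex} has three steps. We first make one
component of the background curvature nonzero. We then insert the waves
\eqref{eq:waves} and remove the oscillating terms of $L_2$ order by order.
Finally, we repeat the construction at many frequencies.

\subsection{Preparing the background curvature}
For a symmetric $2$-tensor $S$, put
\[
 \ell(S)=\Tr\bigl(\Rm\,[dx^1]\,S\bigr).
\]

\begin{lemma}\label{lem:prepare}
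Let $K\subset U$ be compact. There is a metric $g'$, equal to $g$ outside
a compact subset of $U$, such that
\[
 \|g'-g\|_{C^{1,1/3}}+\|R(g')-R(g)\|_{C^0}+\|L_2(g')-L_2(g)\|_{C^0}
\]
is as small as we wish, and with the following property. Near $K$ there is
a smooth tensor $Z=e^2\odot v$, with $v\in\Span(e^4,e^5)$, satisfying
\begin{equation}\label{eq:Z}
 \ell(Z)=1,\qquad |Z|\bigl(|\ell(M_1)|+|\ell(M_1')|\bigr)\le C .
\end{equation}
Here the coframe and $\ell$ are those of $g'$.
\end{lemma}

\begin{proof}
Let $\Pi=\Span(dx^1,dx^3)$, and let $\eta$ be a smooth unit covector in
$\Span(e^1,e^2,e^3)$ orthogonal to $\Pi$. Then
$\Pi^\perp=\Span(\eta,e^4,\dots,e^n)$. The projections of $e^2$ and $e^3$
to $\Pi^\perp$ are $p\eta$ and $q\eta$, where $|q|\le1$. Since
$dx^2\notin\Pi$, we have $p\ne0$, and so $|p|\ge1/C$.

Let $F$ be the bundle of trace-free symmetric tensors $S$ that annihilate
$dx^3$ and satisfy
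\begin{equation}\label{eq:F}
 S(\eta,e^4)=S(\eta,e^5)=\Tr\bigl(S_\perp(M_1')_\perp\bigr)=0 .
\end{equation}
Since $(M_1')_\perp=q^2[\eta]-[e^4]$, the last expression involves only
diagonal entries of $S_\perp$, and $S(\eta,\eta)$ has coefficient $-1$ in
it. The three conditions are therefore independent, and
\[
 \operatorname{rank}F=\tfrac12n(n-1)-4>n .
\]

Put $\ell_3(S)=\Tr(\Rm\,[dx^3]\,S)$. The linear map
$\Rm\mapsto\ell_3|_F$ sends the algebraic curvature tensors onto $F^*$.
Indeed, for $S\in F$ the choice $\Rm=gS$ gives
$\ell_3(S)=-(n-3)|dx^3|^2|S|^2$. The bundle $F$ depends only on the value
of the metric. Hence the $2$-jets of metrics with $\ell_3|_F=0$ form a
submanifold of codimension greater than $n$. By Thom's transversality
theorem, after a $C^\infty$-small perturbation with compact support in $U$,
we may assume that $\ell_3|_F$ does not vanish near $K$. On this
neighborhood choose a section $S_*$ of $F$ with $\ell_3(S_*)=1$, and set
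\[
 S_a=\eta\odot e^a-\ell_3(\eta\odot e^a)S_*\quad(a=4,5),\qquad
 S=\Lambda(S_4\cos\theta+S_5\sin\theta).
\]

Let $\chi$ be a cutoff supported in this neighborhood and equal to $1$
near $K$. Define $g'=g+N^{-2}\chi S(x,Nx^3)$. For fixed $\Lambda$, we have
$g'\to g$ in $C^{1,1/3}$ as $N\to\infty$, and
\[
 \Rm(g')=\Rm(g)+\tfrac12\chi[dx^3]S+O(N^{-1}).
\]
Since $\Tr([dx^3]S)=0$, $\ell_3(S)=0$ and $[dx^3]^2=0$, both $R$ and $L_2$
change by $O(N^{-1})$.

Put $J'=|dx^1\wedge dx^3|^2$. Where $\chi=1$, equations
\eqref{eq:restrict} and \eqref{eq:F} show that the four quantities
\[
 X_4=\ell(e^2\odot e^4),\qquad X_5=\ell(e^2\odot e^5),\qquad
 \ell(M_1),\qquad\ell(M_1')
\]
change, up to $O(N^{-1})$, by
\[
 -J'p\Lambda\cos\theta,\qquad-J'p\Lambda\sin\theta,\qquad
 -J'q\Lambda\cos\theta,\qquad0 .
\]
Choose first $\Lambda$ and then $N$ large. For $g'$ we obtain, near $K$,
\[
 |X|:=(X_4^2+X_5^2)^{1/2}\ge\tfrac12J'|p|\Lambda,\qquad
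 |\ell(M_1)|+|\ell(M_1')|\le2J'\Lambda .
\]
Now $v=(X_4e^4+X_5e^5)/|X|^2$ satisfies \eqref{eq:Z}.
\end{proof}

\subsection{Adding a prescribed function}

\begin{proposition}\label{prop:step}
Let $d\in C_c^\infty(U)$ and $\nu>0$ satisfy $|d|\le\nu^3$. Suppose that
$g$ admits a tensor $Z$ as in \eqref{eq:Z} on an open neighborhood $U'$ of
$\supp d$. For all large $N$ there are smooth metrics $g_N=g+h_N$, with
$h_N$ supported in a fixed compact subset of $U'$, such that
\begin{gather}
 R(g_N)=R(g)+O(N^{-1/3}),\qquad L_2(g_N)=L_2(g)+d+O(N^{-1/3}),
 \label{eq:step-curv}\\
 \|h_N\|_{C^1}\le C\nu N^{-1/3},\qquad\|h_N\|_{C^2}\le C\nu N^{2/3}.
 \label{eq:step-norm}
\end{gather}
\end{proposition}

\begin{proof}
Choose cutoffs $\chi_1,\chi_2\in C_c^\infty(U')$ with values in $[0,1]$,
such that $\chi_2=1$ on $\supp d$ and $\chi_1=1$ on $\supp\chi_2$. In
\eqref{eq:waves} take
\[
 a_1=\nu\chi_1,\qquad a_2=\nu\chi_2,\qquad a_3=\frac{2d}{J\nu^2}.
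\]
Then $|a_i|\le C\nu$ and $\frac12Ja_1a_2a_3=d$. Put $\eps=N^{-1/3}$. We
seek
\[
 h_N=\eps^4H(x,Nx^1,Nx^2),\qquad H=H_0+\eps H_1+\dots+\eps^4H_4 .
\]
We begin with $H=U_1+U_2+U_3$ and add correctors of the two forms
\[
 b(x,\theta_1)Z\qquad\text{and}\qquad\phi(x,\theta)M(\theta_1),
\]
multiplied by powers of $\eps$. The function $b$ will be supported over
$\supp\chi_1$, and $\phi$ over $\supp\chi_2$. Correctors of the second
form will not enter $H_0$.

The tensors $h_N$, $\partial h_N$ and $\eps^2\partial^2h_N$ are smooth
functions of $(x,\theta,\eps)$, evaluated at $\theta=(Nx^1,Nx^2)$. In the
following expansions we treat $\theta$ as an independent variable. By
\eqref{eq:Rm},
\begin{equation}\label{eq:RmN}
 \Rm(g_N)=\Rm(g)+\eps^{-2}\K H+O(\eps),
\end{equation}
and the traces of $g_N$ and $g$ differ by $O(\eps^4)$. Every term of $H$
satisfies $\Tr\K(\cdot)=0$. This proves the first estimate in
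\eqref{eq:step-curv}. Taylor expansion in $\eps$ also gives
\[
 L_2(g_N)=\sum_{j=-4}^0\eps^jF_j(x,\theta)+O(\eps)
\]
with smooth coefficients. For the initial choice of $H$,
Lemma~\ref{lem:cubic} and \eqref{eq:RmN} show that
\begin{equation}\label{eq:initial}
 F_{-4}=F_{-3}=0,\qquad F_{-2}=8\Tr\bigl(\Rm(g)\,\K H_0\bigr).
\end{equation}

\emph{Effect of the first corrector.}
Let $j\in\{-2,-1,0\}$ and add $\eps^{j+2}bZ$ to $H$. The curvature changes
by $\eps^j\K(bZ)+O(\eps^{j+3})$, where
$\K(bZ)=-\frac12\partial_{\theta_1}^2b\,[dx^1]Z$. Each term of $[dx^1]Z$
contains $dx^1\wedge e^2$, a multiple of $\varpi$, in one of its two
slots. Consequently,
\begin{equation}\label{eq:null}
 \K(bZ)\,\K H'=0\qquad\text{for every }H'.
\end{equation}
The large term of \eqref{eq:RmN} therefore does not interact with
$\K(bZ)$. Since $\ell(Z)=1$, the change in $L_2$ is
\begin{equation}\label{eq:first}
 -4\eps^j\,\partial_{\theta_1}^2b+O(\eps^{j+1}).
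\end{equation}

\emph{Effect of the second corrector.}
Now add $\eps^{j+4}\phi M$ to $H$. The curvature changes by
$\eps^{j+2}\K(\phi M)+O(\eps^{j+5})$, so $L_2$ changes by
\[
 8\eps^j\Tr\bigl(\K H_0\,\K(\phi M)\bigr)+O(\eps^{j+1}).
\]
All $\theta$-derivatives of $\phi M$ lie in $\Span(M_1,M_1')$, which is
orthogonal to $M_2$ and $M_3$. By \eqref{eq:restrict}, the waves $U_2$ and
$U_3$ do not contribute. By \eqref{eq:null}, neither does a corrector $bZ$
in $H_0$. Finally, $\K U_1$ contains the factor $[dx^1]$, so only the
derivative $\partial_{\theta_2}^2$ survives against it. Since
$\Tr(M^2)=-2$ for every $\theta_1$, the change is
\begin{equation}\label{eq:second}
 4\eps^jJa_1\,\partial_{\theta_2}^2\phi+O(\eps^{j+1}).
\end{equation}

\emph{The averages.}
Apply \eqref{eq:variation} to $g+sh_N$, $0\le s\le1$, and
$\psi\in C_c^\infty(U)$. Along this path the curvature is
$s\eps^{-2}\K H_0+O(\eps^{-1})$, and the term containing $\nabla^2\psi$ is
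$O(\eps^2)$. Hence
\begin{equation}\label{eq:weak}
\begin{aligned}
 \lim_{N\to\infty}\int\psi L_2(g_N)\,dV_{g_N}
 &=\int\psi\Bigl(L_2(g)
   +\tfrac23\,\overline{\Tr\bigl((\K H_0)^2H_0\bigr)}\Bigr)\,dV_g\\
 &=\int\psi\bigl(L_2(g)+d\bigr)\,dV_g .
\end{aligned}
\end{equation}
The second equality is Lemma~\ref{lem:cubic}. It remains true when a
corrector $bZ$ is added to $H_0$: this leaves $(\K H_0)^2$ unchanged by
\eqref{eq:null}, and $(\varpi\otimes\varpi)Z=0$.

If $F_i=0$ for all $i<j$, then $\eps^{-j}L_2(g_N)$ converges weakly to
$\overline{F_j}$. Thus \eqref{eq:weak} shows that the function
\[
 G=\begin{cases}F_j,&j<0,\\F_0-L_2(g)-d,&j=0,\end{cases}
\]
has zero average in $\theta$.

\emph{Cancellation.}
We treat $j=-2,-1,0$ in turn. Write $G=G_1+G_2$, where $G_1(x,\theta_1)$
is the average of $G$ in $\theta_2$. Outside $\supp\chi_1$ we have $H=0$
and $G=0$. Outside $\supp\chi_2$ the tensor $H$ is independent of
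$\theta_2$, so $G_2=0$ there. On $\supp\chi_2$ we have $a_1=\nu$. We can
therefore solve
\[
 4\,\partial_{\theta_1}^2b=G_1,\qquad
 4J\nu\,\partial_{\theta_2}^2\phi=-G_2
\]
for smooth periodic functions with the required supports, normalized to
have zero average in $\theta_1$ and $\theta_2$ respectively. By
\eqref{eq:first} and \eqref{eq:second}, these correctors remove $G$ and do
not alter the earlier coefficients. After the three steps,
\eqref{eq:step-curv} holds.

Only the first corrector at $j=-2$ changes $H_0$. By \eqref{eq:initial},
at that step $G_1=4\ell(U_1)$, and so $b=-\ell(U_1)$. Thus
\[
 H_0=U_1+U_2+U_3-\ell(U_1)Z .
\]
By \eqref{eq:Z}, this tensor and its first two $\theta$-derivatives are
bounded by $C\nu$. Every other contribution to the norms in
\eqref{eq:step-norm} carries an extra factor of $\eps$. This proves
\eqref{eq:step-norm} for large $N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flex}}

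The constant in \eqref{eq:step-norm} does not depend on the curvature of
the background. We can therefore repeat the construction arbitrarily often
with the same constant.

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
Cover $\supp d$ by finitely many coordinate domains $V_j\Subset\Omega$
whose coordinates extend across their closures. Write $d=\sum_jd_j$ with
$d_j\in C_c^\infty(V_j)$. Fix $\nu>0$, and choose an integer $k$ with
$|d_j|/k\le\nu^3$ for all $j$.

For each $j$ in turn, perform the following step $k$ times: apply
Lemma~\ref{lem:prepare} to the current metric with $K=\supp d_j$, and then
Proposition~\ref{prop:step} with the function $d_j/k$. We keep all metrics
between $g/2$ and $2g$, so one constant $C$, independent of $\nu$ and $k$,
serves for all steps. There are finitely many steps, and each error can be
made arbitrarily small. We can thus arrange that the final metric
$\widetilde g$ satisfies the two curvature estimates. We can also arrange
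that the perturbations from Lemma~\ref{lem:prepare} have total $C^{1,1/3}$
norm less than $\epsilon/2$, and that successive frequencies satisfy
$N_{i+1}\ge2N_i$.

Let $h$ be the sum of the perturbations from Proposition~\ref{prop:step}
in one chart. By \eqref{eq:step-norm}, $\|h\|_{C^1}\le C\nu$ and
\[
 |\partial h(x)-\partial h(y)|
 \le C\nu\sum_i\min\bigl\{N_i^{-1/3},\,N_i^{2/3}|x-y|\bigr\}
 \le C\nu|x-y|^{1/3}.
\]
For the last inequality, split the sum at $N_i=|x-y|^{-1}$ and sum two
geometric series. The number of charts is fixed, so a sufficiently small
initial choice of $\nu$ gives $\|\widetilde g-g\|_{C^{1,1/3}}<\epsilon$.
\end{proof}

\section{Limits above the critical exponent}

The first variation formula also shows that the exponent cannot be
improved.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
We may assume that $\alpha<1$. Fix a test function $\psi$ supported in a
chart, and write $I(g)=\int\psi L_2(g)\,dV_g$. Let $h=g_i-g$, and let
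$\rho$ be its $C^{1,\alpha}$ norm on a fixed compact neighborhood of
$\supp\psi$. We may assume that $\rho$ is small. For $j\ge j_0$, let $h_j$
be the mollification of $h$ at scale $2^{-j}$ by an even kernel. Near
$\supp\psi$,
\[
 |h_{j+1}-h_j|\le C\rho\,2^{-j(1+\alpha)},\qquad
 \|h_j\|_{C^1}\le C\rho,\qquad
 \|h_j\|_{C^2}\le C\rho\,2^{j(1-\alpha)},
\]
with $C$ independent of $i$ and $j$. On the segment from $g+h_j$ to
$g+h_{j+1}$, we therefore have $|\Rm|\le C2^{j(1-\alpha)}$ and
$|\nabla^2\psi|\le C$. By \eqref{eq:variation},
\[
 |I(g+h_{j+1})-I(g+h_j)|\le C\rho\,2^{j(1-3\alpha)} .
\]
In the same way, $|I(g+h_{j_0})-I(g)|\le C\rho$. Since $h$ is smooth,
$I(g+h_j)\to I(g_i)$ as $j\to\infty$. The series converges because
$\alpha>1/3$. Hence $|I(g_i)-I(g)|\le C\rho\to0$.
\end{proof}

\section{Negative mass with positive scalar curvature}

Theorem~\ref{thm:flex} corrects the sign of $L_2$ on any compact set. To
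prove Theorem~\ref{thm:mass}, it suffices to find a metric with $R>0$ and
negative mass for which $L_2$ is positive and integrable near infinity. We
obtain the end from trace-free oscillations in the radial direction.

Write $x=r\omega$ with $\omega\in S^{n-1}$, and put $\tau=(n-4)/2$. For a
symmetric tensor $h$ on $\R^n$, define, with Euclidean traces,
\begin{align*}
 Q(h)&=\Tr\Bigl(\Bigl(\sum_{p,q}(dx^p\otimes dx^q)\,
        \partial_p\partial_qh\Bigr)^2\Bigr),\\
 T^{ij}(h)&=-\sum_{p,q}\Tr\bigl((dx^i\otimes dx^j)(dx^p\otimes dx^q)\,
        \partial_qh\,\partial_ph\bigr).
\end{align*}
For small $h$, equation \eqref{eq:Rm} gives
\begin{equation}\label{eq:LQ}
 L_2(\delta+h)=Q(h)+O\bigl(|h||\partial^2h|^2
 +|\partial h|^2|\partial^2h|+|\partial h|^4\bigr).
\end{equation}
We also have
\begin{equation}\label{eq:QT}
 Q(h)=\partial_i\partial_jT^{ij}(h).
\end{equation}
Indeed, by antisymmetry the only term surviving differentiation is the one
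containing $\partial_i\partial_qh\,\partial_j\partial_ph$, and exchanging
$dx^j$ and $dx^q$ reverses its sign.

Call a tensor \emph{tangential} if it annihilates $\partial_r$. We
identify it, through its orthonormal components, with a tensor on the unit
sphere depending on $r$. The polar form of the Hessian shows, by duality,
that a tangential symmetric tensor $T$ satisfies
\begin{equation}\label{eq:polar}
 \partial_i\partial_jT^{ij}
 =r^{-2}\Div_S\Div_ST-r^{1-n}\partial_r(r^{n-2}\tr T).
\end{equation}
For general $T$, the additional terms contain at most one radial
derivative of the mixed components and at most two of $T^{rr}$.

\subsection{The oscillating profile}

\begin{lemma}\label{lem:loop}
There are a smooth function $\mu>0$ on $S^{n-1}$ and a smooth family
$Y(\omega,\theta)$ of trace-free symmetric tensors on $S^{n-1}$,
$2\pi$-periodic in $\theta$, such that
\[
 \overline Y=0,\qquad|Y|^2=\mu(\omega),\qquad
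 \Div_S\Div_S\bigl(\overline{Y\circ Y}-\tfrac12\mu I\bigr)=0 .
\]
Moreover, for every smooth periodic function $G(\omega,\theta)$ there is a
trace-free family $D(\omega,\theta)$ with $\overline D=0$ and
$\langle Y,D\rangle=G$. It depends smoothly on any parameters in $G$.
\end{lemma}

\begin{proof}
Take a symmetric $n\times n$ matrix whose eigenvalues are distinct and
symmetric about zero. Its orbit $\mathcal O$ under conjugation by $SO(n)$
is connected and invariant under $B\mapsto-B$. For $B\in\mathcal O$, the
trace-free part of $B|_{\omega^\perp}$ is nonzero. Otherwise some
$B-\lambda I$ would have rank at most two, and $\lambda$ would be a
multiple eigenvalue. Let $Y_B(\omega)$ be this trace-free part divided by
its norm.

By symmetry, the average of $Y_B\circ Y_B$ over $\mathcal O$ is
$I/(n-1)\le I/4$. Choose finitely many $B_i\in\mathcal O$ for which the
average is at most $I/3$ at every $\omega$. Choose a smooth loop
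$B(\theta)$ in $\mathcal O$, with $B(\theta+\pi)=-B(\theta)$, that divides
almost all of its time equally among the points $\pm B_i$. Then
$Y_0=Y_{B(\theta)}$ has zero average, and
$A=\frac12I-\overline{Y_0\circ Y_0}$ is positive definite.

The elliptic operator $u\mapsto\langle A,\nabla^2u\rangle$ on $S^{n-1}$
has index zero, and its kernel consists of the constants. So there is a
smooth $\mu\not\equiv0$, unique up to scale, with
$\Div_S\Div_S(\mu A)=0$. If $\mu$ changed sign, a positive function would
be orthogonal to $\mu$. It would then lie in the range of the operator,
contrary to the maximum principle. Hence we may take $\mu\ge0$, and
$\mu>0$ by the strong maximum principle. Set $Y=\sqrt\mu\,Y_0$.

For the last assertion, consider the operator
$E\mapsto\mu E-\overline{\langle Y,E\rangle Y}$ on trace-free tensors at
$\omega$. It is positive definite by the Cauchy--Schwarz inequality, since
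a continuous loop with zero average and constant nonzero norm cannot lie
in a line. Solve
$\mu E-\overline{\langle Y,E\rangle Y}=\overline{GY}$, and put
\[
 D=\mu^{-1}\bigl(G+\langle Y,E\rangle\bigr)Y-E .\qedhere
\]
\end{proof}

\subsection{The asymptotically flat end}

\begin{proposition}\label{prop:end}
Let $0<\beta<\tau/3$ and $c>0$. There is a smooth tangential trace-free
tensor $k$ on $\{r\ge1\}$ with the following properties. The tensor $k$
and its angular derivatives are $O(r^{-\tau-\beta})$, and
$\partial^jk=O(r^{-\tau-j+(j-1)\beta})$ for $j=1,2$. For
$h=cr^{-\tau}\delta+k$,
\begin{equation}\label{eq:endQ}
 Q(h)=\tfrac12(n-3)\beta\mu\,r^{-n-\beta/2}+O(r^{-n-\beta}).
\end{equation}
Furthermore, $r^{n-2}T(h)$ is tangential up to $o(1)$, and
\begin{equation}\label{eq:endT}
 r^{n-2}\tr T(h)\longrightarrow
 (n-3)\bigl(\mu-(n-1)(n-2)c^2\tau^2\bigr)
\end{equation}
uniformly as $r\to\infty$.
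\end{proposition}

\begin{proof}
Put
\[
 \theta=r^\beta,\qquad s=r^{-\beta/2},\qquad t=r^{-\beta},\qquad
 \lambda=\sqrt{1+s}.
\]
We regard $(\omega,\theta,s,t)$ as independent variables, with
$s\in[0,1]$. Then
\[
 r\partial_r=\beta t^{-1}\partial_\theta-\tfrac12\beta s\,\partial_s
 -\beta t\,\partial_t .
\]
Let $K_1$ be the primitive of $Y$ in $\theta$ with zero average. We seek
\[
 k=\beta^{-1}r^{-\tau}\bigl(t\lambda K_1(\omega,\theta)
 +t^2K_2(\omega,\theta,s)\bigr),
\]
where $K_2$ is tangential, trace-free and periodic in $\theta$. The bounds
on $k$ follow from this form.

First take $K_2=0$. The Cartesian components of $r^{\tau+1}\partial h$ are
polynomials in $t$, with coefficients smooth in $(\omega,\theta,s)$. The
radial derivative is $-c\tau\delta+\lambda Y+O(t)$, and the tangential
derivatives are $O(t)$. Let $A=-c\tau I+\lambda Y$ on $T_\omega S^{n-1}$,
and let
\[
 \mathcal N(A)=\sigma_2(A)I-\sigma_1(A)A+A\circ A
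\]
be its second Newton tensor, whose trace is $(n-3)\sigma_2(A)$. By the
definition of $T$ and \eqref{eq:restrict}, the tangential part of
$r^{n-2}T$ is $-2\mathcal N(A)+O(t)$. The mixed part is $O(t)$, because
each of its terms contains a tangential derivative of $h$. The component
$r^{n-2}T^{rr}$ is $O(t^2)$, because each of its terms contains two.

Since $Y$ is trace-free, $|Y|^2=\mu$ and $\overline Y=0$, we have
\begin{equation}\label{eq:sigma2}
\begin{gathered}
 \sigma_2(A)=\binom{n-1}2c^2\tau^2-\tfrac12(1+s)\mu,\\
 \overline{\mathcal N(A)}=\binom{n-2}2c^2\tau^2I
 +(1+s)\bigl(\overline{Y\circ Y}-\tfrac12\mu I\bigr).
\end{gathered}
\end{equation}
In particular, $\sigma_2(A)$ does not depend on $\theta$. We now apply
\eqref{eq:QT}, \eqref{eq:polar} and the remark after it. The remainders in
$T$ contribute at order $t^0$ only when all available radial derivatives
fall on $\theta$. Therefore $r^nQ(h)=F(\omega,\theta,s)+O(t)$, where
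\[
 F=-2\Div_S\Div_S\mathcal N(A)+2(n-3)\,r\partial_r\sigma_2(A)
 +\partial_\theta F_*
\]
for a smooth periodic function $F_*$. By \eqref{eq:sigma2} and
Lemma~\ref{lem:loop},
\[
 \overline F=\tfrac12(n-3)\beta\mu s .
\]

Now include $K_2$, and write $D=\partial_\theta K_2$. The radial
derivative in $r^{\tau+1}\partial h$ changes by $tD+O(t^2)$, and the
tangential derivatives change by $O(t^2)$. So the tangential part of
$r^{n-2}T$ changes by $-2t\,d\mathcal N_A(D)+O(t^2)$, the mixed part by
$O(t^2)$, and the radial component by $O(t^3)$. Only the trace of the
first of these affects $F$. The derivative of $\sigma_2$ at $A$ in the
direction $D$ is $-\lambda\langle Y,D\rangle$, so $F$ changes by
\[
 -2(n-3)\beta\lambda\,\partial_\theta\langle Y,D\rangle .
\]
By the last assertion of Lemma~\ref{lem:loop}, we can choose $D$ with zero
average so that this equals $\overline F-F$. Taking $K_2$ to be a
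primitive of $D$ proves \eqref{eq:endQ}. Finally, \eqref{eq:endT} follows
from \eqref{eq:sigma2} at $s=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mass}}

It remains to attach the end while keeping $R>0$, and to apply
Theorem~\ref{thm:flex}.

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
Put $\beta=\tau-\sigma$, so that $0<\beta<\tau/3$. Choose a smooth
positive radial function $u$ on $\R^n$ with $\Delta u<0$ and $u=r^{-\tau}$
for $r\ge1$. This is possible because $0<\tau<n-2$. Then
$|\nabla u|^2\le C|\Delta u|$, and
\[
 R\bigl((1+cu)\delta\bigr)=-\frac{n-1}{(1+cu)^2}
 \Bigl(c\Delta u+\frac{n-6}{4(1+cu)}c^2|\nabla u|^2\Bigr)>0
\]
for small $c>0$. Fix such a $c$ with
\begin{equation}\label{eq:small-c}
 \int_{S^{n-1}}\bigl((n-1)(n-2)c^2\tau^2-\mu\bigr)<0 .
\end{equation}
Let $k$ be given by Proposition~\ref{prop:end}. Let $\chi$ be a smooth
function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For large
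$\rho$, define
\[
 g_1=\delta+h,\qquad h=cu\,\delta+\chi(r/\rho)\,k .
\]
This metric is complete and asymptotically flat of order
$\tau-\beta=\sigma$.

For $r\le\rho$ we have already shown that $R(g_1)>0$. The linearized
scalar curvature is $\partial_i\partial_jh_{ij}-\Delta\tr h$. Since
$\chi k$ is tangential and trace-free, \eqref{eq:polar} shows that it
contributes only $O(r^{-\tau-2-\beta})$. The nonlinear terms are
$O(r^{-2\tau-2+\beta})$. Hence, for $r\ge\rho$ and uniformly in $\rho$,
\[
 R(g_1)=c(n-1)\tau(n-2-\tau)\,r^{-\tau-2}+O(r^{-\tau-2-\beta}).
\]
Fix $\rho$ so large that $R(g_1)>0$ everywhere.

The error in \eqref{eq:LQ} is $O(r^{-n-\tau+2\beta})$, which is
$O(r^{-n-\beta})$ because $3\beta<\tau$. By \eqref{eq:endQ}, $L_2(g_1)$ is
integrable and is positive outside a compact set.

We next compute the mass. Replacing $P$ in \eqref{eq:mass-def} by its
linearization $P_0(h)$ changes the integrand by $O(r^{-3\sigma-3})$, which
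does not affect the limit. The identity
$\partial_i(P_0^{ijkl}\partial_lh_{jk})=\frac12Q(h)$, which is the
quadratic part of the divergence formula in \cite[Section~3]{GWW1}, gives
\[
 \mass(g_1)=\frac{c_n}2\int_{\R^n}Q(h)\,dx .
\]
Let $\psi_a=1-\chi(r/a)$. By \eqref{eq:QT} and \eqref{eq:endT},
\[
 \int_{\R^n}Q(h)\,dx
 =\lim_{a\to\infty}\int_{\R^n}\langle\nabla^2\psi_a,T(h)\rangle\,dx
 =(n-3)\int_{S^{n-1}}\bigl((n-1)(n-2)c^2\tau^2-\mu\bigr).
\]
Here we used that the tangential part of $\nabla^2\psi_a$ is
$r^{-1}\psi_a'I$, and that $\int_0^\infty\psi_a'\,dr=-1$. Thus
$\mass(g_1)<0$ by \eqref{eq:small-c}.

Choose $d\in C_c^\infty(\R^n)$ with $L_2(g_1)+d>0$ everywhere, and a ball
$\Omega$ containing $\supp d$. Apply Theorem~\ref{thm:flex} with
$\epsilon$ smaller than the minima of $R(g_1)$ and $L_2(g_1)+d$ on the
closure of $\Omega$. The resulting metric has $R>0$ and $L_2>0$
everywhere, and it has the same end as $g_1$. Multiplying a metric by
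$a^2$ multiplies its mass by $a^{n-4}$, so a final rescaling gives the
value $m$.
\end{proof}

\medskip
\noindent\textbf{Data availability.}
No data were used in this work.

\medskip
\noindent\textbf{Declaration of AI use.}
This article was written by an AI system.

\end{document}
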